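\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsfonts}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\K{{\mathbb K}}
\def\P{{\mathbb P}}
\def\EE{{\mathcal E}}
\def\FF{{\mathcal F}}
\def\OO{{\mathcal O}}
\def\UU{{\mathcal U}}
\def\Ss{{\mathcal S}}
\def\g{{\mathfrak g}}
\def\h{{\mathfrak h}}
\newcommand{\lra}{\longrightarrow}
\newcommand{\Hom}{{\rm Hom}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{df}[thm]{Definition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{crl}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{expl}[thm]{Example}
\numberwithin{equation}{section}

\newenvironment{pf}{\noindent{\bf Proof.}}{\hfill $\Box$\vspace{0.3cm}}

\begin{document}

\title[The evenness conjecture for connected Lie groups]
{A disproof of the evenness conjecture \\ for connected Lie groups}
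\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the homotopical equivariant unitary bordism ring $MU^G_*$
has non-zero elements of odd degree for all but finitely many compact
connected semisimple Lie groups~$G$. For the unitary groups, and
likewise for the other classical groups and the symmetric groups, more
is true: once $n$ is large, any given finite abelian group embeds in
$MU^{U(n)}_d$ for every integer~$d$. It also embeds in the geometric
bordism groups of all large dimensions. The classes are detected by
characteristic numbers that arise from resolving the quotient of a
linear action of a finite group.
\end{abstract}

\maketitle

\section{Introduction}

The {\em evenness conjecture\/} predicts that the equivariant unitary
bordism of a compact Lie group $G$ is a free $MU_*$-module on
generators of even degree. It was raised by Rowlett~\cite{Ro} for the
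geometric bordism ring $\Omega^G_*$ of a finite group, and by
Comeza\~na~\cite{Co} for tom Dieck's homotopical bordism ring
$MU^G_*$; see Uribe's survey~\cite{Ur}. Both forms hold for abelian
groups \cite{Lo,Co}. Both fail for certain finite groups.
Samperton~\cite{Sam} found torsion in $\Omega^G_2$, and \'Angel,
Samperton, Segovia and Uribe~\cite{ASSU} identified this torsion with
the Bogomolov multipliers of the Weyl groups of subgroups of~$G$.
S.~Kriz~\cite{Kr} gave finite groups for which $MU^G_*$ cannot be both
flat and concentrated in even degrees.

These examples do not decide the conjecture for connected groups. In
the basic case of the unitary groups, the known results point in its
favor. The ring $MU^*(BU(n))$ is a power series ring on the Chern
classes, and Schwede~\cite{Sch} lifted these classes to a regular
sequence that generates the augmentation ideal of $MU^{U(n)}_*$. To
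our knowledge it has remained open whether $MU^{U(n)}_*$ itself is
concentrated in even degrees, and whether the conjecture fails for any
connected group.

We settle both questions. For every finite abelian group $\Theta$ and
all sufficiently large~$n$, we show that $MU^{U(n)}_d$ contains a copy
of $\Theta$ in {\em every\/} degree $d\in\Z$, and that
$\Omega^{U(n)}_d$ contains one for all large~$d$. The same holds for
$SU(n)$, $SO(n)$, $Spin(n)$, $Sp(n)$ and the symmetric group~$\Ss_n$
(Theorem~\ref{thm_classical}). Moreover, $MU^G_5\neq 0$ for every
compact connected Lie group $G$ of sufficiently large semisimple rank.
Thus {\em only finitely many compact connected semisimple Lie groups
can satisfy the homotopical evenness conjecture\/}
(Theorem~\ref{thm_finite}).

The proof has two parts. For a finite group $W$, we modify a faithful
representation birationally until it maps to a resolution of its own
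quotient. Unramified cohomology classes of $W$ extend over this
resolution, and so do their products. Evaluating them on the integral
fundamental classes of Bai and Xu~\cite{BX} gives $\Q/\Z$-valued
invariants of $MU^W_2$ and $MU^W_5$. We then realize suitable finite
groups $W$ as Weyl groups of closed subgroups of~$G$, and move the
classes from $W$ to~$G$. For surfaces with an action of a finite
group, the use of Bogomolov multipliers and of Weyl groups is due
to~\cite{Sam,ASSU}.

The article is arranged as follows. Section~\ref{sec_review} collects
the results that we quote. In Section~\ref{sec_torsion} we construct
and detect torsion classes, for finite groups in~\ref{ssec_finite} and
for compact Lie groups in~\ref{ssec_lie}. Section~\ref{sec_appl}
applies this to the classical and symmetric groups
in~\ref{ssec_classical}, and to groups with many simple factors
in~\ref{ssec_products}.


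\section{A review of equivariant unitary bordism}
\label{sec_review}

\subsection{Bordism groups} \label{ssec_bordism}

General references for this subsection are \cite{tD} and
\cite[Chapters XV and XXVIII]{Ma}. Representations are complex unless
stated otherwise, and $|V|$ denotes the complex dimension of~$V$.

\subsubsection{Geometric and homotopical bordism}
Let $G$ be a compact Lie group. A {\em unitary $G$-manifold\/} is a
smooth $G$-manifold $M$ with an invariant complex structure on
$TM\oplus\R^j$ for some~$j$. The bordism group of closed unitary
$G$-manifolds of dimension $d$ is denoted by~$\Omega^G_d$.

Let $\UU$ be a complete complex $G$-universe, and let $T^G_k$ be the
Thom space of the tautological bundle over the Grassmannian of
$k$-planes in~$\UU$. The elements of $MU^G_d$ are the stable homotopy
classes of based $G$-maps
\begin{equation} \label{eq_rep}
   S^{V\oplus\R^a}\,\lra\, T^G_k\,, \qquad d\,=\,2|V|+a-2k\,.
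\end{equation}
The Pontryagin--Thom construction defines a homomorphism
$\Omega^G_d\to MU^G_d$. By the unitary form of the theorem of
Br\"ocker and Hook~\cite{BH,Ma}, it induces an isomorphism
\begin{equation} \label{eq_BH}
   {\rm colim}_V\,\,\Omega^G_{d+2|V|}\big(D(V),S(V)\big)
   \,\cong\, MU^G_d\,,
\end{equation}
where the transition maps are given by products with discs. We will
use (\ref{eq_BH}) for finite groups only.

For a finite group $W$, we identify $MU_e(BW)$ with the bordism group
of closed $e$-dimensional unitary manifolds with a free action of~$W$.
It is finitely generated, and it is finite for odd~$e$.

\subsubsection{Fixed point homomorphisms} \label{sssec_fixed}
Let $H$ be a closed subgroup of $G$, with normalizer $N$ and {\em Weyl
group\/} $W=N/H$. Apart from the base point, an $H$-fixed point of
$T^G_k$ consists of an $H$-invariant $k$-plane $\Pi$ and a vector
in~$\Pi^H$. Sending $\Pi$ to $\Pi^H\subset\UU^H$ gives a $W$-map
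$(T^G_k)^H\to\bigvee_jT^W_j$. We restrict (\ref{eq_rep}) to $H$-fixed
points and project to the summand with $2|V^H|+a-2j=e$. This defines a
homomorphism
\[
   \Phi_e:\,\, MU^G_d\,\lra\, MU^W_e\,, \qquad e\equiv d \pmod 2 .
\]
Its geometric counterpart sends $M$ to the $e$-dimensional part
of~$M^H$. If $H$ is normal in $G$, then $\Phi_d$ is left inverse to
inflation. We record the consequence.

\begin{lm} \label{lm_quotient}
If $G'$ is a quotient group of $G$, then $MU^{G'}_d$ is a direct
summand of $MU^G_d$, and $\Omega^{G'}_d$ is a direct summand
of~$\Omega^G_d$.
\end{lm}

\subsection{Integral fundamental classes of derived orbifolds}
\label{ssec_derived}

A {\em stably complex derived orbifold over a space $Y$\/} consists of
an orbifold $\OO$, a map $\OO\to Y$, an orbifold vector bundle $\EE$
on~$\OO$, a section of $\EE$ with compact zero set, and a stable
complex structure on $T\OO-\EE$. Its dimension is
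$\dim\OO-{\rm rk}\,\EE$. The group $d\Omega_e(Y)$ is formed by the
$e$-dimensional ones, up to bordism, shrinking $\OO$ around the zero
set, and stabilization; see~\cite{Pa}. Stabilization replaces $\OO$ by
the total space of a vector bundle, which is added to $\EE$ together
with its tautological section.

If $\OO$ is a manifold, the class of a derived orbifold is that of the
zero set of a transverse perturbation of the section. In general no
such perturbation exists. Nevertheless, Bai and Xu proved the
following theorem by carrying out a proposal of Fukaya and
Ono~\cite{FO}. It also follows from the splitting of
$MU_*(Y)\to d\Omega_*(Y)$ due to Abouzaid and Bai.

\begin{thm}{\rm (\cite{BX,AB})} \label{thm_BX}
For any manifold $Y$ there is a homomorphism
\[
   \mu:\,\, d\Omega_e(Y)\,\lra\, H_e(Y;\Z)
\]
that sends a closed stably complex manifold $f:Z\to Y$ to $f_*[Z]$.
\end{thm}

\subsection{Bogomolov multipliers} \label{ssec_bogomolov}

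The {\em Bogomolov multiplier\/} $B_0(W)$ of a finite group $W$
consists of the classes in $H^2(W;\Q/\Z)$ that vanish on every
subgroup generated by two commuting elements. It is preserved by
pullback along homomorphisms.

Let $U$ be a faithful representation of $W$. Bogomolov's theorem
\cite{Bo}, \cite[Thm 7.1]{CS} says that $B_0(W)$ consists of the
classes that have zero residue at every divisorial valuation of
$\C(U)^W$. On a smooth complex variety, a class of degree two extends
across the generic point of a divisor when its residue vanishes, and
it always extends across a subvariety of codimension at least two.
Hence the theorem has the following consequence.

\begin{prop} \label{prop_bogomolov}
Let $Y\to U/W$ be a resolution of singularities. Let $Y^\circ$ be a
dense Zariski open subset of $U/W$ over which the resolution is an
isomorphism and the action on $U$ is free. For $\beta\in B_0(W)$, the
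pullback of $\beta$ under the classifying map $Y^\circ\to BW$ extends
to a class $\beta_Y\in H^2(Y;\Q/\Z)$.
\end{prop}

We write $\delta:H^e(\,\cdot\,;\Q/\Z)\to H^{e+1}(\,\cdot\,;\Z)$ for
the Bockstein homomorphism. A class in the kernel of $\delta$ lifts to
rational coefficients, so it vanishes on the torsion subgroup of
integral homology.


\section{Constructing torsion classes}
\label{sec_torsion}

\subsection{Finite groups} \label{ssec_finite}

All of our classes originate from free actions of finite groups.

\begin{df}
For a finite group $W$, let $\FF_e(W)$ be the image in $MU^W_e$ of the
torsion subgroup of $MU_e(BW)$.
\end{df}

This is a finite abelian group. We will show that it can be
arbitrarily large for $e=2$ and $e=5$.

\subsubsection{Characteristic numbers from a resolution}

\begin{thm} \label{thm_numbers}
Let $W$ be a finite group and $\beta,\beta'\in B_0(W)$. Let
$\gamma\in H^e(W;\Q/\Z)$ be either $\beta$, with $e=2$, or
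$\beta\cup\delta\beta'$, with $e=5$. Then there is a homomorphism
$I_\gamma:MU^W_e\to\Q/\Z$ such that
\[
   I_\gamma[M]\,=\,\langle\,\gamma,\,[M/W]\,\rangle
\]
for every closed free unitary $W$-manifold $M$ that has finite order
in $MU_e(BW)$.
\end{thm}

\begin{pf}
Choose $U$ and $Y$ as in Proposition~\ref{prop_bogomolov}. Let $F$ be
a $W$-equivariant resolution (see~\cite{Ko}) of the component of
$U\times_{U/W}Y$ that dominates~$U$. It comes with a proper birational
equivariant morphism $\pi:F\to U$ and an invariant morphism
$f:F\to Y$. After shrinking $Y^\circ$, we may assume that $\pi$ maps
$F^\circ=f^{-1}(Y^\circ)$ isomorphically to the preimage of $Y^\circ$
in~$U$. The Borel construction $F_{hW}$ maps to both $BW$ and~$Y$. We
suppress pullback along the first map, and write $f^*$ for pullback
along the second.

As a first step we show that
\begin{equation} \label{eq_bockstein}
   f^*\delta\beta_Y\,=\,\delta\beta \qquad\mbox{in }H^3(F_{hW};\Z)\,.
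\end{equation}
The class $f^*\beta_Y-\beta$ vanishes on
$F^\circ_{hW}\simeq Y^\circ$. So it comes from the second equivariant
cohomology of $F$ with supports in $F\setminus F^\circ$. For any
coefficient group, the ordinary cohomology with these supports
vanishes below degree two. In degree two it has one copy of the
coefficients for each divisorial component of $F\setminus F^\circ$.
The equivariant group in degree two therefore has one copy for each
$W$-orbit of such components. Hence $f^*\beta_Y-\beta$ lifts to
rational coefficients, which proves~(\ref{eq_bockstein}).

Set $\gamma_Y=\beta_Y$, respectively
$\gamma_Y=\beta_Y\cup\delta\beta'_Y$. Since
$\delta(\beta\cup\delta\beta')=\delta\beta\cup\delta\beta'$, we obtain
$\delta(f^*\gamma_Y-\gamma)=0$ in both cases. Thus $f^*\gamma_Y$ and
$\gamma$ agree on the torsion subgroup of $H_e(F_{hW};\Z)$.

\smallskip
We now define $I_\gamma$. By (\ref{eq_BH}), an element $x\in MU^W_e$
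is represented by a compact unitary $W$-manifold $Q$ with an
equivariant map $s:(Q,\partial Q)\to(D(V),S(V))$. Consider the
quotient orbifold
\[
   \OO\,=\,\big((Q\setminus\partial Q)\times F\big)/W\,,
\]
the bundle $\EE$ on $\OO$ associated with $V\oplus U$, and its section
$(s,\pi)$. The zero set is compact because $\pi$ is proper. Together
with $f$, these data form a stably complex derived orbifold of
dimension $e$ over~$Y$. Bordisms of $Q$ give bordisms, and products
with discs give stabilizations. So we have a homomorphism
$\kappa:MU^W_e\to d\Omega_e(Y)$, and Theorem~\ref{thm_BX} allows us to
set
\[
   I_\gamma(x)\,:=\,\langle\,\gamma_Y,\,\mu\kappa(x)\,\rangle\,.
\]

For a free manifold $M$ we take $Q=M$ and $V=0$. Then
$\OO=(M\times F)/W$ is a manifold. Let $Z\subset\OO$ be the zero set
of a transverse, compactly supported perturbation of the section. The
map $\OO\to(M\times U)/W$ is proper of degree one, and $Z$ is
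Poincar\'e dual to the pullback of the Thom class of the bundle
$(M\times U)/W\to M/W$. By the projection formula, $[Z]$ maps
to~$[M/W]$.

An equivariant map $M\to EW$ sends $\OO$ to $F_{hW}$; let
$z\in H_e(F_{hW};\Z)$ be the image of~$[Z]$. If a multiple of $M$
bounds a free unitary $W$-manifold, the same construction for that
manifold shows that $z$ is torsion. We conclude that
\[
   I_\gamma[M]\,=\,\langle f^*\gamma_Y,z\rangle
   \,=\,\langle\gamma,z\rangle\,=\,\langle\gamma,[M/W]\rangle\,.
\]
\end{pf}

\subsubsection{Groups with non-zero numbers} \label{sssec_groups}
We use semidirect products of the kind that Saltman~\cite{Sal} and
Barge~\cite{Ba} considered in the study of multiplicative invariants.
Let $q\geq2$ be an integer, and let $E$ be a finite abelian group such
that
\begin{equation} \label{eq_E}
   q\,|B| \mbox{ divides } |E| \mbox{ for every subgroup }
   B\leq E \mbox{ generated by two elements.}
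\end{equation}
A choice of $r$ generators of $E$ gives an exact sequence of
$E$-lattices
\begin{equation} \label{eq_L}
   0\,\lra\, L\,\lra\,\Z[E]^r\,\lra\,\Z[E]\,\lra\,\Z\,\lra\,0\,.
\end{equation}
Set $A=\Hom(L/qL,\Q/\Z)$ and $W(E,q)=A\rtimes E$. We denote by $\iota$
the automorphism of $W(E,q)$ that is $-1$ on $A$ and the identity
on~$E$.

\begin{prop} \label{prop_groups}
For $W=W(E,q)$ there are a class $\beta\in B_0(W)$ with
$\iota^*\beta=-\beta$, and torsion classes $y\in MU_2(BW)$ and
$x\in MU_5(BW\times BW)$, such that
\[
   \langle\beta,y\rangle\,=\,2/q \qquad\mbox{and}\qquad
   \langle\beta\times\delta\beta,\,x\rangle\,=\,\pm\,8/q\,.
\]
\end{prop}

\begin{pf}
Let $B$ be a subgroup of $E$. By (\ref{eq_L}), the Tate cohomology of
$B$ with coefficients in $L$ is that of $\Z$ shifted by two. So
$H^1(B;L)=0$ and $H^2(B;L)=\Z/|B|$, and the restriction maps are the
natural projections. It follows that $H^1(B;L/qL)$ is the $q$-torsion
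subgroup of $\Z/|B|$. Let $c\in H^1(E;L/qL)$ correspond to $|E|/q$.
This class has order~$q$, and by (\ref{eq_E}) it vanishes on every
subgroup generated by two elements.

The projection $A\rtimes E\to A$ is a cocycle; let $u\in H^1(W;A)$ be
its class. Using the evaluation pairing, define
$\beta=c\cup u\in H^2(W;\Q/\Z)$. Any two elements of $W$ lie in a
subgroup $A\rtimes B$ on which $c$ vanishes, so $\beta\in B_0(W)$.
From $\iota^*u=-u$ we get $\iota^*\beta=-\beta$. In the cohomology
spectral sequence of the extension, $\beta$ is represented by $\pm c$
in $E_2^{1,1}=H^1(E;L/qL)$, a term that receives no differentials.
Hence $\beta$ has order exactly $q$, and there is
$\sigma\in H_2(W;\Z)$ with $\langle\beta,\sigma\rangle=1/q$.

Set $\tau=\sigma-\iota_*\sigma$. Then $\langle\beta,\tau\rangle=2/q$
and $\iota_*\tau=-\tau$, and $\tau$ maps to zero in $H_2(E;\Z)$. Since
$H_1(E;A)$ is annihilated by $q$, the homology spectral sequence shows
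that $q\tau$ lies in the image of $H_2(A;\Z)=\Lambda^2A$. There
$\iota$ acts trivially, so $2q\tau=0$.

The reduced bordism group $\widetilde{MU}_2(BW)$ is isomorphic to
$H_2(W;\Z)$. Let $y$ correspond to~$\tau$. Represent $y$ by a stably
complex surface $S$ over $BW$, and let $P$ be a stably complex
null-bordism over $BW$ of $2q$ copies of~$S$. Both $S\times P$ and
$P\times S$ are bounded by $2q$ copies of $S\times S$. Gluing the
first to the negative of the second defines~$x$.

Choose fundamental chains $s$ and $p$ with $\partial p=2qs$, and a
rational cochain $b$ that represents~$\beta$. The homology class of
$x$ is represented by $s\times p-p\times s$. Up to sign, the value of
$b\times db$ on this cycle is
\[
   b(s)\cdot b(\partial p)\,=\,2q\,b(s)^2\,.
\]
As $b(s)\in2/q+\Z$, this value is congruent to $8/q$ modulo~$\Z$.
\end{pf}

In what follows we use that every subquotient of a finite abelian
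group is isomorphic to a subgroup.

\begin{crl} \label{crl_large}
For every finite abelian group $\Theta$ there is a finite group $W$
such that both $\FF_2(W)$ and $\FF_5(W)$ contain a copy of~$\Theta$.
\end{crl}

\begin{pf}
We may assume that $\Theta=(\Z/m)^t$. Set $q=8m$ and $E=(\Z/q)^3$, so
that (\ref{eq_E}) holds. Let $W$ be the product of $t$ copies of
$W(E,q)\times W(E,q)$. For $e=2$ and $e=5$,
Proposition~\ref{prop_groups} provides a cohomology class and a
torsion bordism class of degree $e$ on each copy. The order of their
pairing is divisible by~$m$, and classes from different copies pair to
zero. So the $t$ homomorphisms of Theorem~\ref{thm_numbers} map
$\FF_e(W)$ onto a subgroup of $(\Q/\Z)^t$ that contains $(\Z/m)^t$.
\end{pf}

\subsection{Compact Lie groups} \label{ssec_lie}

In this subsection $G$ is a compact Lie group and $H$ is a closed
subgroup whose Weyl group $W=N/H$ is finite. In terms of Lie algebras,
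finiteness means that $(\g/\h)^H=0$.

\subsubsection{Homotopical classes}
A free $W$-manifold induces a $G$-manifold, but the latter need not be
unitary. In homotopical bordism this can be corrected by an Euler
class.

\begin{thm} \label{thm_homotopical}
Let $R$ and $R'$ be representations of $N$, possibly zero, that contain
no $H$-invariant line. Then $MU^G_d$ contains a copy of $\FF_e(W)$ for
$d=e+2|R|-2|R'|$. If $G$ is finite and $R'=0$, then so
does~$\Omega^G_d$.
\end{thm}

\begin{pf}
Let $M$ be a closed free unitary $W$-manifold of dimension $e$, viewed
as an $N$-manifold, and set
\[
   Z\,=\,G\times_N\big(M\times\P(R\oplus\C)\big)\,.
\]
Let $\xi_0$ and $\xi_1$ be the $G$-vector bundles on $Z$ induced by
$\g/\h$ and $R'$. Then $TZ=\xi_0\oplus\eta$, where the tangent bundle
$\eta$ along the fibers of $Z\to G/N$ is stably complex.

Embed $Z$ equivariantly in some $V\oplus\R^a$, with normal
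bundle~$\nu$. The bundle $\nu\oplus\xi_0$ is stably inverse to~$\eta$.
After enlarging $V$ and $a$, it thus inherits a complex structure.
Collapsing, and then including $\nu$ as a summand, we obtain a map of
Thom spaces
\begin{equation} \label{eq_PT}
   S^{V\oplus\R^a}\,\lra\,{\rm Th}(\nu)\,\lra\,
   {\rm Th}(\nu\oplus\xi_0\oplus\xi_1)\,\lra\, T^G_k
\end{equation}
of degree $d$ in the sense of~(\ref{eq_rep}). The same construction
applies to bordisms, so it defines a homomorphism
$\theta:MU_e(BW)\to MU^G_d$.

We determine the $H$-fixed points. Since $W$ acts freely on $M$, the
stabilizer of a point $[g,m,\ell]\in Z$ is contained in $gHg^{-1}$. A
closed subgroup of $G$ is not properly contained in any of its
conjugates. So the point is fixed by $H$ if and only if $g\in N$ and
the line $\ell$ is $H$-invariant, that is, $\ell=0\oplus\C$. Hence
$Z^H=M$ as a $W$-manifold. Along $Z^H$ we have $\xi_0^H=\xi_1^H=0$ and
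$\eta^H=TM$.

On fixed points, (\ref{eq_PT}) is therefore the Pontryagin--Thom map
of~$M$, and $\Phi_e\theta[M]=[M]$ in $MU^W_e$. The image under $\theta$
of the torsion subgroup is thus a finite subgroup of $MU^G_d$ that
maps onto $\FF_e(W)$.

If $G$ is finite and $R'=0$, then $Z$ is a unitary $G$-manifold, and
$\theta$ factors through~$\Omega^G_d$.
\end{pf}

\subsubsection{Geometric classes}
To obtain unitary manifolds for a connected group, we replace the
orbit $G/H$ by a compactification of its complexification.

\begin{thm} \label{thm_geometric}
Let $G$ be connected. Assume that $H$ contains a connected semisimple
subgroup $\Gamma$ that is normal in $N$ and whose centralizer in $G$
lies in~$H$. Let $R$ be a representation of $N$ with $R^\Gamma=0$.
Then $\Omega^G_d$ contains a copy of $\FF_e(W)$ for
$d=e+2\dim(G/H)+2|R|$.
\end{thm}

\begin{pf}
The smooth affine variety $X^\circ=G_\C\times_{H_\C}R$ carries
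commuting actions of $G_\C$ and~$W$, where $n\in N$ acts by
$[g,v]\mapsto[gn^{-1},nv]$. By equivariant resolution~\cite{Ko}, it
has a smooth projective $(G_\C\times W)$-equivariant compactification
$X$ whose boundary is a divisor with normal crossings. Sending a free
manifold $M$ to $(X\times M)/W$ defines a homomorphism
$\theta:MU_e(BW)\to\Omega^G_d$.

We look for the points $x\in X^H$ with $(T_xX)^\Gamma=0$. At a fixed
point of the boundary, $\Gamma$ preserves each branch of the divisor.
It acts trivially on the normal line of the branch, since it has no
non-trivial characters. So there are no such points on the boundary.
As a $G$-manifold, $X^\circ$ is isomorphic to
$G\times_H(\g/\h\oplus R)$; see~\cite{Mo}. Its $H$-fixed set is
therefore $N/H$. The tangent representation at these points is
$(\g/\h)_\C\oplus R$, which has no $\Gamma$-invariants by our
assumptions.

Assign to a closed unitary $G$-manifold the union of those
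$e$-dimensional components of its $H$-fixed set whose normal
representation has no $\Gamma$-invariants. This union is
$W$-invariant, since $\Gamma$ is normal in $N$, and we obtain a
homomorphism $\Omega^G_d\to\Omega^W_e\to MU^W_e$. The $H$-fixed set of
$(X\times M)/W$ is $(X^H\times M)/W$. So $\theta[M]$ is sent to the
class of $(N/H\times M)/W=M$, and we conclude as before.
\end{pf}


\section{Classical groups and products of simple groups}
\label{sec_appl}

It remains to find closed subgroups with suitable Weyl groups. In a
classical group of large rank, any finite group can be arranged to
occur. Products of groups of small rank have far fewer subquotients.
There we use that the group $E$ of~\ref{sssec_groups} can be chosen to
be an elementary abelian $2$-group.

\subsection{Classical and symmetric groups} \label{ssec_classical}

\begin{thm} \label{thm_classical}
For every finite abelian group $\Theta$ there is an integer $n_0$ with
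the following property. Let $n\geq n_0$, and let $G$ be a compact Lie
group that has one of
\[
   PU(n)\,,\quad PSO(n)\,,\quad PSp(n)\,,\quad \Ss_n
\]
as a quotient. Then $MU^G_d$ contains a copy of $\Theta$ for every
$d\in\Z$, and $\Omega^G_d$ contains a copy of $\Theta$ for all
sufficiently large~$d$.
\end{thm}

\begin{pf}
By Lemma~\ref{lm_quotient}, we may assume that $G$ is one of the four
groups listed. Choose $W$ as in Corollary~\ref{crl_large}. By a
theorem of Frucht~\cite{Fr}, $W$ is the automorphism group of a finite
simple graph in which every vertex has degree three. Let $v$ be the
number of its vertices and $w$ the number of its edges, and set
$n_0=25w$.

\smallskip
We first consider $\widetilde G=SO(n)$, $U(n)$ or $Sp(n)$, acting on
$\K^n$ for $\K=\R$, $\C$ or~$\mathbb H$. Let $\Gamma=SO(3)^v$, with
one factor for each vertex. For an edge $\{i,j\}$, let $V_{ij}$ be the
tensor product of the standard real representations of the factors $i$
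and~$j$. These representations are absolutely irreducible and pairwise
non-isomorphic. We embed $\Gamma$ in $\widetilde G$ by writing
\[
   \K^n\,=\,\bigoplus_{\{i,j\}}\,(V_{ij}\otimes\K)
            \,\oplus\,\K^{\,n-9w}\,.
\]
The centralizer of $\Gamma$ in the isometry group of $\K^n$ is
$U(1,\K)^w\times U(n-9w,\K)$. Let $C$ be its intersection
with~$\widetilde G$, set $H=\Gamma C$, and let $N$ be the normalizer
of $H$ in~$\widetilde G$.

The group $N$ permutes the three-dimensional simple ideals of~$\h$.
Those belonging to $\Gamma$ have a fixed subspace of codimension $27$
in~$\K^n$. Those belonging to $C$ have one of codimension at most~$4$.
So $N$ is the normalizer of~$\Gamma$.

An element of $N$ permutes the factors of $\Gamma$ and the isotypic
components of~$\K^n$, and hence induces an automorphism of the graph.
The kernel of the resulting homomorphism $N\to W$ is $H$, since all
automorphisms of $SO(3)$ are inner. Every automorphism of the graph is
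induced by an isometry that permutes the summands and their tensor
factors. For $\K=\R$, its determinant can be corrected by $-1$ on one
of the nine-dimensional spaces~$V_{ij}$. Thus $N/H\cong W$. As $H$
contains the center of $\widetilde G$, we may pass to the adjoint
group $G$, where the images of $\Gamma$ and $H$ satisfy the
assumptions of Theorem~\ref{thm_geometric}.

Through ${\rm Aut}(\Gamma)=SO(3)\wr\Ss_v$, the group $N$ acts on the
$v$-th tensor powers of the irreducible representations of $SO(3)$ of
dimensions $3$ and~$5$. These two representations contain no
$\Gamma$-invariant line, and their dimensions are coprime. Letting $R$
and $R'$ range over their direct sums, $|R|-|R'|$ takes all integer
values and $|R|$ takes all large values. Theorems
\ref{thm_homotopical} and~\ref{thm_geometric} give the claim, with
$e=2$ for even $d$ and $e=5$ for odd~$d$.

\smallskip
Now let $G=\Ss_n$. Let $\Gamma=\Ss_5^{\,v}$ act on the disjoint union,
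over all edges $\{i,j\}$, of the sets of maps
$\{i,j\}\to\{1,\dots,5\}$. Set $H=\Gamma\times\Ss_{n-25w}$, where the
second factor permutes the remaining points.

The normalizer $N$ permutes the normal subgroups of $H$ that are
isomorphic to the alternating group~$A_5$. Those belonging to the
vertices move $75$ points, and any other one moves $5$ points. So $N$
normalizes~$A_5^v$, and as before it maps onto~$W$. Since
${\rm Aut}(A_5)=\Ss_5$, the kernel is generated by $\Gamma$ and the
centralizer of~$A_5^v$. The non-trivial orbits of $A_5^v$ are pairwise
non-isomorphic and have self-normalizing stabilizers, so this
centralizer is $\Ss_{n-25w}$. Thus $N/H\cong W$.

The group $N$ maps to ${\rm Aut}(A_5^v)=\Ss_5\wr\Ss_v$. We conclude by
Theorem~\ref{thm_homotopical}, using the $v$-th tensor powers of
irreducible representations of $\Ss_5$ of dimensions $4$ and~$5$.
\end{pf}

\subsection{Groups with many simple factors} \label{ssec_products}

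Set $q=32$ and $E=(\Z/2)^7$. Then (\ref{eq_E}) holds. Let $L$ be as in
(\ref{eq_L}), with $r=7$, and let $L_1$ and $L_2$ be its pullbacks
under the two projections of $E'=E\times E$. Define
\[
   D\,=\,L_1\oplus L_2\oplus\Z[E']\,,\qquad
   W\,=\,\Hom(D/qD,\Q/\Z)\rtimes E'\,,\qquad
   \widehat W\,=\,W\rtimes\langle\iota\rangle\,,
\]
where $\iota$ again acts by $-1$ on the first factor of $W$ and
trivially on~$E'$.

\begin{lm} \label{lm_What}
The group $\FF_5(\widehat W)$ is non-zero.
\end{lm}

\begin{pf}
The group $W(E,q)\times W(E,q)$ is a retract of $W$, compatibly with
$\iota$ acting on both factors. Let $\gamma\in H^5(W;\Q/\Z)$ be the
pullback of the class $\beta\times\delta\beta$ of
Proposition~\ref{prop_groups}, and let the free $W$-manifold $M$
represent the image of~$x$. Then
$\langle\gamma,[M/W]\rangle=\pm1/4$. Moreover $\iota^*\gamma=\gamma$,
since $\iota$ changes the sign of both factors of~$\gamma$.

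The restriction to $W$ of the free manifold $\widehat W\times_WM$ is
the disjoint union of $M$ and its twist by~$\iota$. By
Theorem~\ref{thm_numbers}, $I_\gamma$ takes the value $1/2$ on it.
\end{pf}

\begin{lm} \label{lm_SO3}
For some $k$, the group $SO(3)^k$ has a finite subgroup with Weyl
group~$\widehat W$.
\end{lm}

\begin{pf}
Let $E_0=(\Z/2)^5$, a group of order $q$, and let $J$ be the quotient
of $\Z[E_0]$ by the sum of all group elements. The coinvariants of $J$
are $\Z/q$. Consider the lattice $\Lambda=D\otimes J$ for the group
$P=E'\times E_0$, and let $k$ be its rank. Its $E_0$-coinvariants are
$D/qD$.

The characters $\chi:P\to\{\pm1\}$ that occur in $\Lambda\otimes\Q$
are those that are non-trivial on~$E_0$. For each of them, choose a
basis $\psi_1,\dots,\psi_m$ of $\Hom_P(\Lambda,\Z_\chi)$ and form the
block of coordinates
\[
   5\psi_1\,,\quad 5(\psi_1+3\psi_2)\,,\quad\dots\,,\quad
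   5(\psi_1+3\psi_m)\,.
\]
Together, these blocks embed $\Lambda$ in $5\Z^k$ with finite index,
and $P$ acts by sign changes of the coordinates. The characters that
occur generate the dual of $P$, and some three of them have trivial
product. Hence $P$ embeds in the group $\{\pm1\}^k$ of sign changes,
and $-1\notin P$.

\smallskip
We claim that a sign change $\varepsilon$ that preserves $\Lambda$
lies in $P\times\{\pm1\}$. The image of $\Lambda$ in $(\Z/3)^k$ is the
sum of its isotypic parts, so it is spanned by the indicator vectors
of the blocks. Therefore $\varepsilon$ acts on each block by a single
sign~$\varepsilon_\chi$. It thus acts as an element of $\Q[P]$, and
preserves the summand $\Z[E']\otimes J$ of~$\Lambda$. This summand is
a quotient ring of~$\Z[P]$. Lift $\varepsilon(1)$ to
$u=\sum u_g\,g\in\Z[P]$. Then $\chi(u)=\varepsilon_\chi$ for all
$\chi$ that are non-trivial on~$E_0$. Let $\bar u_g$ be the average of
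the coefficients of $u$ over the coset~$gE_0$. Parseval's identity
gives
\[
   \sum_{g\in P}\,(u_g-\bar u_g)^2\,=\,
   \frac1{|P|}\sum_{\chi|_{E_0}\neq1}\chi(u)^2\,=\,\frac{q-1}{q}\,.
\]
The contribution of one coset to the left hand side is
$\frac1q\sum(u_g-u_h)^2$, summed over the unordered pairs in that
coset. If $u$ is not constant on the coset, this is at least
$(q-1)/q$. Equality holds only if all coefficients but one are equal
and the remaining one differs by~$1$. Hence $u$ is the sum of an
element $\pm g$ and an $E_0$-invariant element. So $\varepsilon=\pm g$,
as claimed.

\smallskip
Write $O(2)^k=T\rtimes\{\pm1\}^k$ with $T=\Hom(\Z^k,S^1)$. Restriction
maps $T$ onto $T'=\Hom(\Lambda,S^1)$. The kernel $K$ is finite and
contains $(\Z/5)^k$. Set
\[
   \bar H\,=\,K\rtimes E_0\,\subset\, O(2)^k\,\subset\, SO(3)^k\,.
\]
The projection of $\bar H$ to each factor has a unique subgroup of
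order~$5$, so the normalizer of $\bar H$ lies in $O(2)^k$. It
normalizes $K=\bar H\cap T$, and hence its sign changes
preserve~$\Lambda$. By the claim, it lies in
$T\rtimes(P\times\{\pm1\})$.

Modulo $K$, it is the normalizer of $E_0$ in
$T'\rtimes(P\times\{\pm1\})$, which is
$(T')^{E_0}\rtimes(P\times\{\pm1\})$. Since
$(T')^{E_0}=\Hom(D/qD,S^1)$, the Weyl group of $\bar H$
is~$\widehat W$.
\end{pf}

\begin{thm} \label{thm_finite}
There is an integer $r_0$ such that $MU^G_5$ has non-zero torsion for
every compact connected Lie group $G$ of semisimple rank at
least~$r_0$. In particular, $MU^G_*$ is concentrated in even degrees
for only finitely many compact connected semisimple Lie groups~$G$.
\end{thm}

\begin{pf}
The adjoint group of $G$ is a product of simple groups. If one of them
has sufficiently large rank, it is classical, and
Theorem~\ref{thm_classical} applies with $\Theta=\Z/2$. Otherwise, for
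$r_0$ large, there are at least $k$ factors, with $k$ as in
Lemma~\ref{lm_SO3}. By Lemma~\ref{lm_quotient} we may assume that
$G=G_1\times\dots\times G_k$, with each $G_i$ simple.

Choose a root of $G_i$. Let $S_i$ be the associated simple subgroup of
rank one, and let $T_i$ be the identity component of the kernel of the
root. Let $N_i$ and $C_i$ be the normalizer and the centralizer
of~$S_i$, so that $N_i/C_i={\rm Aut}(S_i)=SO(3)$. The identity
component $C_i^\circ$ contains~$T_i$. Its centralizer therefore lies
between $S_i$ and the centralizer $S_iT_i$ of $T_i$, and so has
commutator subgroup~$S_i$. Hence every element that normalizes
$C_i^\circ$ lies in~$N_i$.

Let $H\subset\prod N_i$ be the preimage of the finite subgroup
$\bar H\subset SO(3)^k$ of Lemma~\ref{lm_SO3}. Its identity component
is $\prod C_i^\circ$, so its normalizer in $G$ lies in $\prod N_i$.
The Weyl group of $H$ is therefore~$\widehat W$.
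Theorem~\ref{thm_homotopical}, with $R=R'=0$, and Lemma~\ref{lm_What}
show that $MU^G_5$ has non-zero torsion.

The last statement follows because there are only finitely many
compact connected semisimple Lie groups of each rank.
\end{pf}

\begin{expl}
The lattice $L$ used above has rank $6\cdot128+1=769$, so that
\[
   k\,=\,(2\cdot769+128^2)\cdot31\,=\,555582\,.
\]
Thus $MU^G_5\neq0$ for $G=SU(2)^n$ and for $G=U(2)^n$ whenever
$n\geq555582$. For these groups $MU^*(BG)$ is a power series ring over
$MU^*$ on generators of even degree, so the classes vanish after
completion.
\end{expl}

\begin{rem}
The bounds in Theorems \ref{thm_classical} and~\ref{thm_finite} are
effective but large, and we have not tried to optimize them. We do not
determine which groups of small rank satisfy the evenness conjecture.
For the geometric bordism of connected groups, our results cover only
those that have a simple factor of large rank.
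\end{rem}


\end{document}
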